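\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tD}{\widetilde{\Delta}}

\begin{document}

\title{Log del Pezzo reductions in dimension $6$ and the Fine--Panov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symplectic Fano $6$-manifold with a Hamiltonian $S^1$-action is diffeomorphic to a smooth complex Fano $3$-fold, as conjectured by Fine and Panov. The diffeomorphism preserves $c_1$, and the $3$-fold has a $\C^*$-action with the same fixed point data. The main step is to find a ruling on a resolution of the central reduced space whose fibre meets the orbifold locus and the fixed locus at most three times. This ruling allows us to replace the reduced space by a complex log del Pezzo surface, from which the $3$-fold is built.
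\end{abstract}

\tableofcontents

\section{Introduction}

A closed connected symplectic manifold $(M,\omega)$ is a \emph{symplectic Fano manifold} if $[\omega]=c_1(M)$. Smooth complex Fano varieties are the basic examples, and this article is concerned with whether the symplectic condition allows any other topology.

It does not in dimension $4$, where every example is a del Pezzo surface (see the survey \cite{Sa}). It does in dimension $12$ and above, where there are examples with infinite fundamental group \cite{Re,FP1}. For dimension $6$, Fine and Panov proposed the following \cite[Conjecture 1.4]{FP2}.

\begin{conjecture}\label{conj}
A symplectic Fano $6$-manifold that admits a non-trivial Hamiltonian $S^1$-action is diffeomorphic to a smooth complex Fano $3$-fold.
\end{conjecture}

Lindsay and Panov \cite{LP} showed that such a manifold is simply connected and has $c_1c_2=24$. Starting from their theorem, we prove the conjecture in a more precise form.

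\begin{theorem}\label{main}
Let $(M,\omega)$ be a symplectic Fano $6$-manifold with an effective Hamiltonian $S^1$-action. Then there is a smooth complex Fano $3$-fold $Z$ with a $\C^*$-action such that the following holds.
\begin{enumerate}
\item There is an orientation preserving diffeomorphism $M\to Z$ which pulls $c_1(Z)$ back to $c_1(M)$.
\item The fixed sets of $M$ and $Z$ are diffeomorphic, and corresponding components have the same weights.
\end{enumerate}
\end{theorem}

We do not claim that the diffeomorphism in the first statement is equivariant or symplectic. The classification of Fano $3$-folds gives the following consequence.

\begin{corollary}\label{cor}
Symplectic Fano $6$-manifolds $M$ with a non-trivial Hamiltonian $S^1$-action fall into finitely many diffeomorphism types. They satisfy the sharp bounds $c_1^3(M)\le 64$ and $b_2(M)\le 10$. If $b_2(M)\geq 6$, then $M$ is diffeomorphic to the product of $S^2$ and a del Pezzo surface.
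\end{corollary}

Conjecture \ref{conj} was known under various additional hypotheses. Tolman \cite{To} and McDuff \cite{Mc} settled the case $b_2=1$. Cho \cite{Cho} classified the semi-free actions; see also Kessler and Wardenski \cite{KW}. When the circle is part of a Hamiltonian $2$-torus, Charton, Sabatini and Sepe \cite{CSS} treated tall actions, and Charton and Kessler \cite{CK} treated GKM actions. Several of these works identify $M$ up to equivariant symplectomorphism. The general case is recorded as open in \cite{KSZ}. Our proof uses none of these classifications.

\subsection{Projective models and the proof of Theorem \ref{main}}

We now describe the argument and state its two intermediate results. Normalise the Hamiltonian $H$ by the weight sum formula (\ref{wsum}). The reduced space $M_0$ is then a symplectic analogue of a log del Pezzo surface; this observation goes back to Futaki \cite{Fu} and Cho \cite{Cho}. In Section \ref{secres} we define a resolution $Y\to M_0$. Let $B\subset Y$ be the preimage of the points with non-trivial stabiliser, let $K$ be the canonical class of $Y$, and let $\omega_0$ be the pull-back of the reduced symplectic class.

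\begin{theorem}\label{projmodel}
There exist a smooth projective rational surface $W$ and an isometry $H^2(W,\Z)\cong H^2(Y,\Z)$, preserving the canonical class and the positive cone, with the following properties. The classes of the components of $B$ are represented by the components of a simple normal crossing divisor on $W$, and $\omega_0$ is positive on every other irreducible curve of $W$.
\end{theorem}

{\bf Finding a ruling.} A configuration of symplectic surfaces in a rational $4$-manifold need not have any complex realisation, so Theorem \ref{projmodel} has to use the rest of $M$. It does so through the next result, in which $J$ is a generic almost complex structure making $B$ holomorphic.

\begin{theorem}\label{ruling}
If $b_2(Y)\ge 2$, there is a class $f\in H^2(Y,\Z)$ in the closed positive cone, non-negative on all $J$-holomorphic curves, such that $f^2=0$, $K\cdot f=-2$ and $B\cdot f\le 3$. Moreover, no component of $B$ has intersection $3$ with $f$.
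\end{theorem}

The class $f$ comes from a reduced space close to an extremum of $H$. Adding up the wall-crossing terms of the Duistermaat--Heckman formula expresses $-K$ as an effective divisor plus a nef class. Smoothness of $M$ at the opposite extremum imposes an integrality condition on the coefficients of this divisor, and this bounds $B\cdot f$. The horizontal part of $B$ then consists of at most a section and a double cover of the base, and we can write down equations for it. Rulings were used to compare symplectic divisors with K\"ahler ones by Li and Ning \cite{LN}, under the hypothesis $[\omega]\cdot(K+B)<0$, which we do not have here.

{\bf Building the $3$-fold.} The Fano condition implies that $Y$ dominates all the reduced spaces of $M$. It also implies that any curve which collapses as we move away from level $0$ is either in the orbifold locus or is a $(-1)$-curve. Since $(-1)$-curves are detected by cohomology, $W$ admits the same sequence of contractions as $Y$. We obtain $Z$ from the resulting family of divisors on $W$ by the construction of Altmann and Hausen \cite{AH}. Finally we compare $M$ and $Z$ using Jupp's classification of $6$-manifolds, as is done in \cite{To,CK}. The method of resolving reduced spaces and studying holomorphic curves on the resolutions is taken from \cite{Mc,LP}.

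{\bf Outline of the paper.} Section \ref{secprel} recalls known results. Section \ref{secres} describes the resolved reduced spaces, and Section \ref{secmodels} shows that they are controlled by level $0$. Theorems \ref{ruling} and \ref{projmodel} are proved in Sections \ref{secruling} and \ref{secproj}. We construct $Z$ in Section \ref{secfano} and finish the proof in Section \ref{secfinal}. The appendix contains a lemma on deformations of rational surfaces.

\section{Preliminaries}\label{secprel}

From now on $M$ is as in Theorem \ref{main}. Results of \cite{LP} are numbered as in the arXiv version.

\subsection{Hamiltonian circle actions}

{\bf Weights and levels.} By \cite[Proposition 1.9]{LP} we can normalise $H$ so that
\begin{equation}\label{wsum}
H(F)=-(w_1+w_2+w_3)
\end{equation}
for every fixed component $F$ with weights $w_1,w_2,w_3$. All critical values are then integers. We write $H(M)=[-u,v]$, and denote the extremal fixed components by $M_{\min}$ and $M_{\max}$. Note that $u=1$ if and only if $\dim M_{\min}=4$, and that $u\ge 3$ if $M_{\min}$ is a point.

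For an integer $c$, the subscripts $c-$ and $c+$ stand for any level in $(c-1,c)$ and $(c,c+1)$ respectively. We also fix levels $t_0\in(-u,-u+1)$ and $t_1\in(v-1,v)$.

A positive weight $w$ at $F$ gives a gradient sphere with generic stabiliser $\Z_w$ going up from $F$. Its area is a positive integer, equal to the variation of $H$ on it divided by $w$. So it ends at a level at least $H(F)+w$.

\begin{theorem}[{\cite[Theorem 1.2]{LP}}]\label{LPmain}
$M$ is simply connected, and each of $M_{\min}$, $M_{\max}$ is diffeomorphic to a point, a $2$-sphere or a del Pezzo surface.
\end{theorem}

By \cite{Li}, all reduced spaces $M_t=H^{-1}(t)/S^1$ are simply connected too.

{\bf Equivariant classes.} Choose the generator $x\in H^2(BS^1,\Z)$ so that $c_1^{S^1}(M)$ restricts to $H(F)x$ at the points of each fixed component $F$. For $\alpha\in H^2_{S^1}(M,\Q)$, let $\alpha(F)x$ be its restriction to a point of $F$. For $t\notin\Z$, let $\alpha_t\in H^2(M_t,\Q)$ be its restriction to $H^{-1}(t)$. Then $e_t=x_t$ is the Euler class. Since $c_1^{S^1}(M)$ is the equivariant symplectic class, the class $\omega_t$ of the reduced form is
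\begin{equation}\label{DH}
\omega_t=c_1^{\rm orb}(M_t)-te_t .
\end{equation}

\subsection{Local K\"ahler structures and resolutions}

For $t\notin\Z$ the space $M_t$ is a symplectic orbifold with cyclic stabilisers. Its orbifold locus consists of \emph{isotropy curves} and \emph{maximal points}, which are the traces of isotropy $4$-manifolds and of isotropy spheres.

By \cite[Theorem 5.1, Proposition 5.6]{LP} we can fix an invariant compatible metric on $M$ that is K\"ahler near the isotropy spheres and near the fixed components of dimension at most $2$. It can be chosen so that the reduced metrics are toric near the maximal points. In these regions the action is locally holomorphically linear, and the gradient flow induces holomorphic maps between reduced spaces.

\begin{theorem}[{\cite[Section 5.3, Appendix A]{LP}; see also \cite{Chen}}]\label{resol}
For $t\notin \Z$, the K\"ahler structure near the maximal points of $M_t$ extends to a neighbourhood of the orbifold locus. Let $\widehat M_t\to M_t$ be a holomorphic resolution of the underlying space at the maximal points. Then $\widehat M_t$ has a symplectic form which is K\"ahler over a small neighbourhood of the orbifold locus and is the reduced form elsewhere. Its class differs from $\omega_t$ by a combination of exceptional curves.
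\end{theorem}

This combination can be made arbitrarily small by shrinking the neighbourhoods in which the singular points are resolved.

\subsection{Curves in symplectic $4$-manifolds}

Let $W$ be a closed symplectic $4$-manifold with canonical class $K$ and a compatible almost complex structure $J$. A \emph{curve} means a reduced irreducible $J$-holomorphic curve. A class is \emph{effective} if it is a sum, possibly empty, of classes of curves. Distinct curves meet non-negatively. The number $p_a(C)=1+\frac12(C^2+K\cdot C)$ is at least the geometric genus of $C$, with equality exactly when $C$ is embedded.

The following combines Taubes' theorem \cite{Ta} with the wall-crossing formula \cite{LL}. On a projective rational surface it follows from Riemann--Roch.

\begin{theorem}\label{taubes}
Suppose $b_1(W)=0$ and $b^+(W)=1$. Let $A$ be an integral class with $k=\frac12(A^2-K\cdot A)\ge0$. Then either $K-A$ is effective, or $A$ is represented by a sum of curves passing through any $k$ given points.
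\end{theorem}

When $b^+=1$, the \emph{positive cone} is the component of $\{A^2>0\}$ containing the symplectic class. A class in it has negative definite orthogonal complement, and is positive on every non-zero class in the closure of the cone.

\subsection{Simply connected $6$-manifolds}

\begin{theorem}[\cite{Ju,Zh}]\label{jupp}
Let $M$ and $Z$ be closed, oriented, simply connected smooth $6$-manifolds with torsion-free homology and equal $b_3$. Any isomorphism $H^2(Z,\Z)\to H^2(M,\Z)$ preserving the cubic form, the class $w_2$ and the linear form $p_1$ is induced by an orientation preserving diffeomorphism.
\end{theorem}

\section{Resolutions of the reduced spaces}\label{secres}

In this section we place the cohomology of all reduced spaces in one lattice. The description of wall-crossing by weighted blow-ups is standard \cite{GS,Go}. We give it in toric terms, since we need to keep track of several coefficients.

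\subsection{The linear model}\label{seclinear}

Let $\C^*$ act on $\C^3$ with a primitive weight vector $\mathbf w=(w_1,w_2,w_3)$, and put $c=-(w_1+w_2+w_3)$. Let $\nu_1,\nu_2,\nu_3$ be the images of the standard basis in $N=\Z^3/\Z\mathbf w$. The reduced space above level $c$ is the toric surface with cones $\langle\nu_i,\nu_j\rangle$, where $\{i,j,k\}=\{1,2,3\}$ and $w_k>0$. Below level $c$ one takes the cones with $w_k<0$. The vector $\nu_i$, if non-zero, is $\mu_i=\gcd(w_j,w_k)$ times a primitive vector, and $\mu_i$ is the order of the generic stabiliser on $\{z_i=0\}$.

A primitive vector $n$ in such a cone defines a toric curve $D_n$ on a birational model. It has a unique lift $n^\pm\in\Q^3_{\ge0}$ whose $k$-th coordinate vanishes, where the sign is that of $w_k$. Fix a linear splitting $N\to\Z^3$, $n\mapsto\tilde n$, and define numbers $\delta_\pm(n)$, $r_\pm(n)$, $\xi(n)$ by
$$\delta_\pm(n)=1-\sum_i n_i^\pm,\qquad n^\pm+r_\pm(n)\mathbf w=\tilde n,\qquad n^--n^+=\xi(n)\mathbf w .$$
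Whenever the terms are defined, it follows at once that
\begin{equation}\label{local}
\xi\ge0,\qquad r_+-r_-=\xi,\qquad \delta_--\delta_+=c\,\xi,\qquad \delta_\pm+c\,r_\pm\in\Z .
\end{equation}

These numbers have the following meaning. On a toric resolution, the orbifold canonical class pulls back to $K+\sum\delta_\pm(n)D_n$. The Euler class is represented by $\sum r_\pm(n)D_n$. Modulo $\Z$, the number $r_\pm(n)$ records the element of the stabiliser determined by a small meridian of $D_n$, so it is independent of all choices. Finally, $\xi(n)>0$ exactly when $D_n$ lies over the fixed locus.

An orbit with stabiliser $\Z_m$ is modelled on the orbit of $(0,0,1)$ with $w_3=m$. So $\delta$ and $r \bmod \Z$ are defined near all orbifold points of all $M_t$.

\subsection{The surfaces $Y_t$}

\begin{definition}
Let $t\notin\Z$. At each maximal point of $M_t$, with cone $\langle \nu_i,\nu_j\rangle$, subdivide the cone by all primitive vectors in the triangle with vertices $0,\nu_i,\nu_j$. Denote the result by $Y_t\to M_t$, and the preimage of the orbifold locus by $B_t$. Put
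$$\Delta_t=\sum\delta(D)D,\qquad \rho_t=\sum r(D)D \mod \Z,$$
where $D$ runs over the components of $B_t$.
\end{definition}

Two consecutive vectors of the subdivision span, with $0$, a triangle with no other lattice points. Hence $Y_t$ is smooth, and $B_t$ has simple normal crossings. We have extracted exactly the curves with $\delta\ge0$. This is the terminal model of the orbifold, which does not depend on local coordinates. The gradient flow therefore identifies these data for all $t$ between two consecutive integers.

The coefficients of $\Delta_t$ lie in $[0,1)$. An isotropy curve of order $\mu$ has coefficient $1-1/\mu\geq 1/2$. Distinct isotropy curves are disjoint in $Y_t$, since blowing up a common point would give a further curve with $\delta\ge0$. If $K_t$ is the canonical class of $Y_t$, then (\ref{DH}) becomes
\begin{equation}\label{DH2}
\omega_t=-(K_t+\Delta_t)-te_t .
\end{equation}

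Now let $c\in(-u,v)$ be an integer. Call the side of $c$ that faces $0$ \emph{inner} and the other side \emph{outer}; for $c=0$ make either choice. By (\ref{local}), $\delta$ is at least as large on the inner side as on the outer side. So near a fixed component at level $c$, the fan of the inner surface refines that of the outer surface. Elsewhere the gradient flow identifies the two surfaces.

We define $Y_c$, $K_c$ and $\Delta_c$ to be those of the inner side. A fixed component $F$ at level $c$ gives an effective divisor $\xi_F=\sum\xi(n)D_n$ on $Y_c$. These divisors have disjoint supports, and we write $\xi_c$ for their sum. Let $B_c$ be the union of the inner configuration and the support of $\xi_c$.

\begin{lemma}\label{wall}
\begin{enumerate}
\item The outer surface is obtained from $Y_c$ by successively blowing down components of $\xi_c$ that are contracted in $M_c$. If $c=0$, nothing is blown down. The configurations $B_{c\pm}$ lie in the images of $B_c$, and a component of $B_c$ not in $\xi_c$ belongs to both of them.
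\item Suppose that a component $G$ of $\xi_F$ is a curve on $Y_{c-}$ which is not in $B_{c-}$. Then $F$ has weights $(w,-a,-b)$ with $w,a>0$, $b\ge0$ and $\gcd(a,b)=1$. The coefficient of $G$ in $\xi_F$ is $1/w$.
\item If in addition $c>0$, then $G$ is a sphere contracted in $M_c$. It meets at most two other components of $B_c$, once each, and these are disjoint from each other.
\end{enumerate}
\end{lemma}

\begin{proof}
1. A refinement of smooth two-dimensional fans is a sequence of blow-ups. A vector $n$ with $\xi(n)=0$ has $n^+=n^-$, so it plays the same role on both sides. If $c=0$ then $\delta_+=\delta_-$.

2. The curve $G$ is neither exceptional over $M_{c-}$ nor an isotropy curve. So $G=D_n$ where $n=\nu_i$ is primitive, and $n^-$ is the $i$-th basis vector. Since $n^+=n^--\xi(n)\mathbf w$ is non-negative and $\xi(n)>0$, only $w_i$ can be positive. Then $n_i^+=0$, which gives $\xi(n)=1/w_i$. Primitivity says that the other two weights are coprime.

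3. If $b=0$ then $a=1$ and $c=1-w\le0$. So $F$ is a point, and $G$ is the strict transform of $\PP(a,b)\subset M_{c-}$. The two poles of $\PP(a,b)$ have stabilisers $\Z_a$ and $\Z_b$. At each pole, $G$ meets at most one component, which is an exceptional curve over the pole or an isotropy curve through it. No isotropy curve contains both poles, because $\gcd(a,b)=1$. Distinct isotropy curves are disjoint in $Y_c$, so the claim follows.
\end{proof}

\subsection{The lattice}

We write $Y=Y_0$, $B=B_0$, $K=K_0$, $\Delta=\Delta_0$ and $\Lambda=H^2(Y,\Z)$. Every $Y_t$ is a blow-down of $Y$. Hence $\Lambda$ is the orthogonal sum of $\Lambda_t=H^2(Y_t,\Z)$ and the exceptional classes $E_1,\dots,E_k$ of the successive blow-downs. We regard all classes on $M_t$ and $Y_t$ as elements of $\Lambda\otimes\R$.

The space $M_{t_0}$ is a weighted projective plane, an $S^2$-bundle over $S^2$, or a del Pezzo surface. It follows that every $Y_t$ is simply connected with $b^+=1$.

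\begin{lemma}\label{jump}
For $\alpha\in H^2_{S^1}(M,\Q)$ and an integer $c\in(-u,v)$ we have
\begin{equation}\label{jumpeq}
\alpha_{c+}-\alpha_{c-}=\sum_{H(F)=c}\alpha(F)\,\xi_F .
\end{equation}
In particular $e_{c+}-e_{c-}=\xi_c$. Moreover $K=K_t+\sum E_i$, and $e_t\equiv\rho_t$ modulo $\Lambda$.
\end{lemma}

\begin{proof}
A multiple of $\alpha$ is the class of an equivariant line bundle that descends to $M_{c-}$ and $M_{c+}$. The gradient flow identifies the two resulting bundles on $Y_c$ outside $\xi_c$. Their difference is therefore a divisor supported on $\xi_c$. Its coefficients can be computed in the linear model, where $\alpha=\alpha(F)x$, and they are given by $r_+-r_-=\xi$. This proves (\ref{jumpeq}).

Applied to $c_1^{S^1}(M)$, the formula says that $c_1^{\rm orb}$ jumps by $c\xi_c$. Since $\delta_--\delta_+=c\xi$, the two sides induce the same canonical class on $Y_c$. This gives the formula for $K$.

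Finally, take a closed surface in $Y_t$ transverse to $B_t$, remove small discs around the intersection points, and choose a connection on $H^{-1}(t)\to M_t$. Modulo $\Z$, the integral of the curvature is the sum of the holonomies around the boundary circles. As the discs shrink, each holonomy tends to the element of the stabiliser recorded by $r$. So $e_t$ and $\rho_t$ take the same value modulo $\Z$ on the surface. Since $\Lambda_t$ is unimodular, $e_t\equiv\rho_t$.
\end{proof}

Thus $\omega_t$ is a continuous, piecewise affine function on $[-u,v]$, with derivative $-e_t$, and $\omega_0=-(K+\Delta)$. For $-u<t<v$ it lies in the positive cone. It vanishes on the components of $B_t$ contracted in $M_t$, and is positive on the other components. The classes $\omega_{-u}$ and $\omega_v$ are the pull-backs of the symplectic classes of $M_{\min}$ and $M_{\max}$.

\begin{lemma}\label{sign}
\begin{enumerate}
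\item We have $K\cdot\omega_t<0$ for $-u<t<v$, and also at an extremal level if the extremum has dimension $4$.
\item Let $A\in\Lambda$ satisfy $A^2=K\cdot A=-1$. If $\omega_t\cdot A\ge0$ for one $t\in(-u,v)$, then this holds for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The function $\varphi(t)=\sqrt{\omega_t^2}$ is concave (compare \cite{Lin}). Indeed, it is concave between integers because $b^+=1$, and at an integer $c$ its derivative jumps by $-\xi_c\cdot\omega_c/\varphi(c)\le0$. By (\ref{DH2}), for $t\notin\Z$ we have
$$-K\cdot\omega_t\ \ge\ -(K_t+\Delta_t)\cdot\omega_t=\varphi(t)\big(\varphi(t)-t\varphi'(t)\big)\ \ge\ \varphi(t)\varphi(0).$$
By continuity $-K\cdot\omega_t\ge\varphi(t)\varphi(0)$ on all of $[-u,v]$.

2. Let $t\notin\Z$. By Theorem \ref{resol}, the pair $(\Lambda,K)$ is the lattice and canonical class of a symplectic blow-up of $Y_t$ whose symplectic class is arbitrarily close to $\omega_t$. Theorem \ref{taubes} gives $\omega_t\cdot A\ge0$ or $\omega_t\cdot(K-A)\ge0$. These conditions are closed in $t$, so one of them holds at every level. By 1 they cannot hold simultaneously. The claim follows because $(-u,v)$ is connected.
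\end{proof}

\section{Models of the central reduced space}\label{secmodels}

The results of this section will be applied twice, first to $Y$ itself and then to a projective surface.

\begin{definition}\label{modeldef}
A \emph{model} is a closed simply connected symplectic $4$-manifold $W$, with a compatible almost complex structure and an isometry $H^2(W,\Z)\cong\Lambda$ preserving the canonical class and the positive cone. We require the classes of the components of $B$ to be represented by chosen smooth curves with simple normal crossings, and $\omega_0$ to be positive on every other curve.
\end{definition}

We denote the chosen configuration by $B$ as well. Theorem \ref{projmodel} says that there is a projective model.

\begin{lemma}\label{sympmodel}
For a suitable symplectic form and a generic compatible $J$ making $B$ holomorphic, $(Y,J)$ is a model.
\end{lemma}

\begin{proof}
Apply Theorem \ref{resol} to $Y\to M_\varepsilon$, with $\varepsilon>0$ small. The components of $\xi_0$ lie over the K\"ahler part of $M_\varepsilon$ and are holomorphic there. So all components of $B$ are symplectic, and they are holomorphic near their intersections. Hence there are compatible $J$ making $B$ holomorphic.

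For generic such $J$, any curve $C\not\subset B$ is regular. If $g\le p_a(C)$ is its geometric genus, then $g-1-K\cdot C\ge0$, so $C^2\ge p_a(C)-1$. If $C^2\ge0$, then $\omega_0\cdot C>0$. Otherwise $C^2=K\cdot C=-1$.

In the latter case we argue as follows. The symplectic class is positive on the exceptional curves, whose intersection matrix is negative definite. It is therefore $\omega_\varepsilon$ minus an effective combination of them, and so $\omega_\varepsilon\cdot C>0$. Lemma \ref{sign} gives $\omega_{-\varepsilon}\cdot C\ge0$. Since $2\omega_0=\omega_\varepsilon+\omega_{-\varepsilon}+\varepsilon\xi_0$, we get $\omega_0\cdot C>0$.
\end{proof}

\subsection{Moving away from level $0$}

Let $W$ be a model. A \emph{$t$-curve} is a curve of $W$ whose orthogonal projection to $\Lambda_t$ is non-zero. The class of a $t$-curve is by definition this projection.

\begin{proposition}\label{propagate}
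The following holds for all $t\in(-u,v)$.
\begin{enumerate}
\item Distinct $t$-curves meet non-negatively, and $t$-curves have $p_a\ge0$. The remaining curves of $W$ form a basis of the lattice $\Lambda_t^\perp$.
\item The components of $B_t$ are represented by $t$-curves, compatibly with the blow-downs of Lemma \ref{wall}.
\item The class $\omega_t$ is positive on all other $t$-curves.
\item If $W$ is projective, the curves that are not $t$-curves are contracted by a morphism $W\to W_t$ to a smooth projective surface, on which $B_t$ has simple normal crossings.
\end{enumerate}
If $\dim M_{\max}=4$, then $\omega_v$ is positive on all $t_1$-curves, and similarly for $M_{\min}$.
\end{proposition}

\begin{proof}
By symmetry we may assume $t\ge0$. At $t=0$ there is nothing to prove. Suppose that the statements hold at an integer $c\ge0$.

{\it Step 1: the blow-downs.} Let $E$ be a $c$-curve with $E^2=K\cdot E=-1$. Projection to $E^\perp$ sends $C$ to $C+(C\cdot E)E$. For $c$-curves other than $E$, this decreases neither their mutual intersections nor $p_a$. The curves contracted by $Y_c\to Y_{c+}$ are $c$-curves, so we can apply this remark to them in turn.

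No other $c$-curve projects to zero. Indeed, such a curve has $\omega_c$-degree zero. By 3 it is a component of $B_c$ contracted in $M_c$, and these components are linearly independent. This proves 1 and 2 on $(c,c+1)$. It also proves 4, since we blow down curves of a simple normal crossing divisor with the same weighted dual graph as in $Y_c$.

{\it Step 2: curves whose area vanishes.} Let $C$ be a $(c+)$-curve not in $B_{c+}$. Let $g$ be the affine function equal to $\omega_t\cdot C$ on $[c,c+1]$. It is positive just to the right of $c$. This follows from $g(c)>0$, unless $C$ comes from a component of $B_c$. In that case $C$ is the class of a holomorphic curve in $M_t$ for $t$ close to $c$, and the claim holds too.

Suppose that $g(s)=0$, where $s\in(c,c+1]$ and $\omega_s^2>0$. Then $C^2<0$. Since $g$ is decreasing and $s>0$, formula (\ref{DH2}) gives
$$-(K_{c+}+\Delta_{c+})\cdot C=g(0)>0 .$$
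As $\Delta_{c+}\cdot C\ge0$, we have $K\cdot C<0$. Together with $p_a(C)\ge0$, this yields $C^2=K\cdot C=-1$.

By Lemma \ref{sign}, $\omega_t\cdot C$ cannot become negative. So $s=c+1$, which proves 3 on $(c,c+1)$. If $s=v$ and $\dim M_{\max}=4$, then $C$ has area zero and $K_{c+}-C$ has negative area on $M_{\max}$. This contradicts Theorem \ref{taubes}, and proves the last assertion of the proposition.

{\it Step 3: the level $s=c+1<v$.} Let $C$ be as above with $g(s)=0$. For $t$ slightly larger than $s$,
$$0\le\omega_t\cdot C=g(t)-(t-s)\,\xi_s\cdot C .$$
Hence $\xi_s\cdot C<0$. Since $C$ meets the components of $B_{s-}$ non-negatively, $C\cdot G<0$ for some component $G$ of $B_s$ not in $B_{s-}$. Any such $G$ is a sphere whose area decreases to zero at $s$, by Lemma \ref{wall}. The computation in Step 2 gives $G^2=K\cdot G=-1$. Now $(C-G)^2\ge0$ and $\omega_s^\perp$ is negative definite, so $C=G$.

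We have shown that $\omega_s$ is non-negative on all curves of $W$. Also, every $s$-curve of degree zero has the class of a component of $B_s$ contracted in $M_s$.

Conversely, let $G$ be any component of $B_s$ not in $B_{s-}$. Since $\omega_s\cdot(K-G)<0$, the class $G$ is effective on $W$ by Theorem \ref{taubes}. Projecting to $\Lambda_s$, we write $G$ as a sum of $s$-curves of degree zero. The contracted components of $B_s$ are linearly independent, so $G$ is itself an $s$-curve. This proves 1--3 at $s$.

If $W$ is projective, $G$ is a smooth rational curve on $W_s=W_{s-}$. By Lemma \ref{wall}(3), adding it to the configuration creates no tangency and no triple point. This proves 4 at $s$.
\end{proof}

\subsection{Divisors on a model}

By Proposition \ref{propagate}, a divisor on $Y_t$ supported on $B_t$ has a total transform on $W$. This is a combination of curves of $W$ with the same class, computed by the usual rule at each blow-down. It is effective, or integral, if the original divisor is. In this way we regard $\xi_c$ and $\rho_t$ as divisors on $W$, the latter with coefficients modulo $\Z$.

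Let $\tD_t$ be the total transform of $\Delta_t$ minus the integral combination of contracted curves that represents $K-K_t$. Then $\tD_0=\Delta$, and (\ref{local}) gives the following relations between divisors on $W$:
\begin{equation}\label{global}
\tD_{c-}-\tD_{c+}=c\,\xi_c,\qquad \rho_{c+}-\rho_{c-}\equiv\xi_c,\qquad \tD_{t_1}+v\rho_{t_1}\equiv0 .
\end{equation}
Here $\equiv$ means congruence of coefficients modulo $\Z$. The last relation comes from the linear model at $M_{\max}$.

\subsection{The extremal levels}

If $M_{\min}$ is a point, then $Y_{t_0}$ is a projective toric surface. If $u=v=1$, the action is semi-free without isolated fixed points, and $Y=Y_{t_0}$ is a symplectic Fano $4$-manifold with canonical class $K$ \cite[Section 3]{LP}. In that case we regard $Y_{t_0}$ as a del Pezzo surface.

\begin{lemma}\label{cone}
In both cases, the class of every $t_0$-curve of a model lies in the closed cone of curves of the projective surface $Y_{t_0}$.
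\end{lemma}

\begin{proof}
This is clear for components of $B_{t_0}$. Any other $t_0$-curve $C$ has $(K_{t_0}+\Delta_{t_0})\cdot C<0$. Indeed, $-(K_{t_0}+\Delta_{t_0})$ is a positive multiple of $\omega_{t_0}$ in the first case. In the second case it equals $\omega_0$, and no curve is contracted in $M_0$. So either $C$ lies in the closed positive cone, or $C^2=K\cdot C=-1$. In the latter case $C$ is effective on $Y_{t_0}$ by Riemann--Roch.
\end{proof}

\begin{lemma}\label{toricend}
Suppose that $W$ is a projective model and $M_{\min}$ is a point. Then $(W_{t_0},B_{t_0})$ is isomorphic to the toric pair $(Y_{t_0},B_{t_0})$, compatibly with the identification of their lattices. The same holds for $M_{\max}$.
\end{lemma}

\begin{proof}
Let $L$ be an invariant curve of $Y_{t_0}$ not in $B_{t_0}$. Then $K\cdot L<0$, so $L^2\ge-1$, and $L$ is effective on $W_{t_0}$ by Riemann--Roch. In particular $-K_{t_0}$, which is the sum of all invariant curves, is effective on $W_{t_0}$.

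If $L^2=-1$, then $L$ is a primitive class spanning an extremal ray of the cone of curves of $Y_{t_0}$. By Lemma \ref{cone}, it is represented on $W_{t_0}$ by a $(-1)$-curve. If $L^2\ge0$, the same lemma shows that $L$ is nef on $W_{t_0}$. On a rational surface with $-K$ effective, a nef class with $-K\cdot L\ge2$ has no base points \cite[Theorem III.1]{Ha}. A general member of $|L|$ is then smooth. It is connected, because $L$ is big or primitive, and it is rational by adjunction.

These curves and $B_{t_0}$ form an anticanonical cycle with $b_2(W_{t_0})+2$ components. A triple point could only occur for three lines in $\PP^2$, but there at least two of the lines are general. Such a cycle is the boundary of a toric structure \cite[Theorem 1.2]{BMSZ}. The fan is determined by the self-intersections, so it is the fan of $Y_{t_0}$.
\end{proof}

\section{Proof of Theorem \ref{ruling}}\label{secruling}

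In this section $W=(Y,J)$ is the model of Lemma \ref{sympmodel}, and $b_2(Y)\ge2$. We reverse the action if necessary, so that
$$u\ge v .$$
A \emph{fibre class} is a class $f\in\Lambda$ in the closed positive cone, with $f^2=0$ and $K\cdot f=-2$, that is non-negative on all curves of $W$. A curve $C$ is \emph{horizontal} if $C\cdot f>0$, and is a \emph{section} if $C\cdot f=1$. We call a component of $B$ \emph{new} if it is a $t_0$-curve not in $B_{t_0}$, and \emph{old} otherwise.

\subsection{The choice of the fibre class}

\begin{lemma}\label{old}
There is a fibre class for which the old horizontal components of $B$ are at most two sections. If there are two, one of them has positive coefficient in $\Delta_{t_0}$. If $u\le2$, there are none.
\end{lemma}

\begin{proof}
If $u=1$, then $v=1$ and $B_{t_0}$ is empty. By Lemma \ref{cone} we can take the class of any conic bundle on the del Pezzo surface $Y_{t_0}$.

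If $M_{\min}$ is a sphere, take the fibre of the bundle $Y_{t_0}\to M_{\min}$. It is a positive multiple of $\omega_{-u}$, so it is a fibre class by Proposition \ref{propagate}. The configuration $B_{t_0}$ consists of one isotropy section for each weight greater than $1$ at $M_{\min}$. This gives the claim.

It remains to treat the case when $M_{\min}$ is a point, so that $u\ge3$.

{\bf Case one: $Y_{t_0}=\PP^2$.} Here $B_{t_0}$ is empty or is a single isotropy line. Let $L$ be the class of a line, and $E$ the exceptional class of the last blow-down in $Y\to Y_{t_0}$. Take $f=L-E$. By Proposition \ref{propagate} and Step 1 of its proof, a curve of $W$ projects in $\Z L\oplus\Z E$ to $0$, to $E$, or to a class $dL-mE$ with $d\geq1$, $m\ge0$ and $p_a\ge0$. The last condition implies $m\le d$, so $f$ is a fibre class. The only possible old horizontal components are the curve projecting to $E$ and the isotropy line.

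{\bf Case two: $Y_{t_0}\ne\PP^2$.} The rays of $Y_{t_0}$ are spanned by the primitive vectors $n$ in the triangle $T$ with vertices $\nu_1,\nu_2,\nu_3$. If $n$ is a vertex of $T$, then $D_n$ is not in $B_{t_0}$. If $n$ is interior to $T$, then $\delta(n)>0$. A pair of opposite primitive vectors $\pm n\in T$ defines a ruling whose horizontal invariant curves are the sections $D_{\pm n}$. Its fibre is a fibre class by Lemma \ref{cone}. So we need such a pair containing a vertex or an interior point of $T$.

Some pair $\pm n$ exists, since $Y_{t_0}$ is a toric blow-up of a Hirzebruch surface. Suppose that both vectors lie in the interiors of edges of $T$. Choose coordinates $(x,y)$ so that $n=(0,1)$ and the common vertex of the two edges has $x=p\ge1$. The other two vertices have $x\le-1$. The edges lie on lines $y=1+sx$ and $y=-1+s'x$, with $s'-s=2/p$.

The slice of $T$ at $x=1$ is $[s'-1,s+1]$. It is a vertex if $p=1$, and has length at least $1$ otherwise. So it contains a lattice point $m$. The slice at $x=-1$ is $[-s'-1,-s+1]$, which contains $-m$ in its interior. Thus $-m$ is interior to $T$, unless this slice is the third edge.

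In the remaining case $s$ and $s'$ are integers, so $p\le2$. If $p=1$, then $m$ is a vertex. If $p=2$, then after a shear the vertices are $(2,1)$, $(-1,1)$ and $(-1,-2)$. These generate a sublattice of index $3$, whereas the $\nu_i$ generate $N$. So the pair $\pm m$ always works.
\end{proof}

\subsection{The new components}

Consider the effective divisor
$$\Theta=\sum_{-u<c<v}(v-c)\,\xi_c$$
on $W$. The next lemma is where the smoothness of $M$ along $M_{\max}$ enters.

\begin{lemma}\label{new}
The coefficient $\theta$ of a new component $R$ in $\Theta$ is a positive integer. If $v\ge2$, then $\theta\ge2$.
\end{lemma}

\begin{proof}
Summing (\ref{global}) over all levels gives
$$0\equiv\tD_{t_1}+v\rho_{t_1}\equiv\tD_{t_0}+v\rho_{t_0}+\Theta .$$
The curve $R$ has coefficient zero in $\tD_{t_0}$ and in $\rho_{t_0}$, so $\theta\in\Z$.

Let $c\le0$ be the smallest integer in $(-u,v)$ for which $R$ is in $B_c$. The configuration $B_{c-}$ is either $B_{t_0}$ or is contained in $B_{c-1}$, so it does not contain $R$. Also $R$ is not blown down in $Y_{c-}$, since it is a $t_0$-curve. By Lemma \ref{wall}, $R$ has coefficient $1/w$ in $\xi_F$, for some $F$ at level $c$ with positive weight $w$. Hence $\theta\ge(v-c)/w>0$.

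The gradient sphere of weight $w$ going up from $F$ shows that $v\ge c+w$. Suppose that $v\geq 2$ and that equality holds. Then this sphere ends on $M_{\max}$, so some non-zero weight at $M_{\max}$ is divisible by $w$. There are at least two non-zero weights at $M_{\max}$, so (\ref{wsum}) gives $v>w\ge c+w$. This is a contradiction. Therefore $\theta>1$ when $v\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ruling}]
Take $f$ from Lemma \ref{old}, and let $d$ be the sum of $R\cdot f$ over all new components $R$. It suffices to show that $d\le2$, and that for $d=2$ there is at most one old horizontal component.

By (\ref{DH2}) and Lemma \ref{jump},
$$\omega_{-u}=-(K+\tD_{t_0})+ue_{t_0},\qquad \omega_v=-(K+\tD_{t_0})-ve_{t_0}-\Theta .$$
Eliminating $e_{t_0}$, we obtain
\begin{equation}\label{antican}
-K=\Phi+\frac{v\,\omega_{-u}+u\,\omega_v}{u+v},\qquad\text{where}\quad \Phi=\tD_{t_0}+\frac{u}{u+v}\,\Theta .
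\end{equation}
By (\ref{global}) we have $\Delta=\tD_{t_0}-\sum_{c<0}c\,\xi_c$. Since $u(v-c)/(u+v)\ge-c$ for $c\ge-u$, it follows that $\Phi\ge\Delta\ge0$. Clearly also $\Phi\ge\tD_{t_0}$. We now intersect (\ref{antican}) with $f$. The left hand side gives $2$, and every term on the right is non-negative.

Suppose that $v\ge2$. By Lemma \ref{new}, each new component has coefficient at least $2u/(u+v)\ge1$ in $\Phi$. So $d\le2$. If $d=2$, every old horizontal component has coefficient zero in $\Phi$. By Lemma \ref{old} there is then at most one of them.

Suppose that $v=1$. The class $\omega_v$ is integral and lies in the positive cone, so $\omega_v\cdot f\ge1$. Hence
$$2\ \ge\ \frac{u(d+1)+\omega_{-u}\cdot f}{u+1}.$$
For $u\ge3$ this gives $d\le1$, and for $u=2$ it gives $d\le2$. For $u=1$ we also have $\omega_{-u}\cdot f\ge1$, so again $d\le2$. In the last two cases there are no old horizontal components.
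\end{proof}

\section{Proof of Theorem \ref{projmodel}}\label{secproj}

If $b_2(Y)=1$, then $(\Lambda,K)$ is the lattice of $\PP^2$ and there are no exceptional curves. The components of $B$ are then pairwise disjoint, so there is at most one. We take for $W$ the plane with a smooth curve of the same degree, if $B$ is non-empty. From now on $b_2(Y)\ge2$, and $f$ is the class given by Theorem \ref{ruling}.

\subsection{The $J$-holomorphic fibration}

The following lemma is of a well-known type. We include a proof because $J$ is not generic along $B$. A \emph{fibre} is a sum of curves with total class $f$.

\begin{lemma}\label{fibres}
Each point of $Y$ lies on exactly one fibre. There are finitely many reducible fibres, say $\ell$. Each is a tree of embedded spheres, with the same weighted dual graph and multiplicities as a degenerate fibre of a complex ruled surface. Their complement is an $S^2$-bundle over a sphere $\Sigma^\circ$ with $\ell$ punctures. There is a section $S$, and every section is an embedded sphere. The lattice $\Lambda$ is generated by $S$ and the components of fibres.
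\end{lemma}

\begin{proof}
The class $f$ is primitive, since $K$ is characteristic, $f^2=0$ and $K\cdot f=-2$. The class $K-f$ is negative on $f$, so it is not effective. By Theorem \ref{taubes}, each point lies on a fibre.

Every component of a fibre is orthogonal to $f$. So each connected part of a fibre has square zero and is a multiple of $f$, and fibres are connected. A curve orthogonal to $f$ that meets a fibre is contained in it. Hence two fibres that meet have the same support. By Zariski's lemma on their intersection matrix they coincide, and the components of a fibre are linearly independent.

An irreducible fibre is an embedded sphere by adjunction. In a reducible fibre all components have negative square, and one of them, $E$, has $K\cdot E<0$. Thus $E^2=K\cdot E=-1$. Project the other components to $E^\perp$, and repeat until only $f$ remains. These projections do not decrease $p_a$, and each component ends up as a $(-1)$-class or as $f$. So all components have $p_a=0$ at every stage, and meet the contracted one at most once. Components that meet the contracted one meet each other afterwards. By reverse induction, the configuration is a tree at every stage, and each step is inverse to the blow-up of a smooth point or a node of the fibre.

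If there are reducible fibres with $n_1,\dots,n_\ell$ components, these span, together with $f$, a sublattice of $f^\perp$ of rank $1+\sum(n_j-1)$. So $\ell$ is finite and $b_2(Y)\ge2+\sum(n_j-1)$. By automatic transversality \cite{HLS}, the irreducible fibres form an $S^2$-bundle over a connected oriented surface $\Sigma^\circ$ with $\ell$ ends. Therefore
$$2+b_2(Y)=\sum(n_j+1)+2\chi(\Sigma^\circ)\le\sum(n_j+1)+4-2\ell .$$
Both inequalities must be equalities, so $\Sigma^\circ$ is a punctured sphere.

Take $A\in\Lambda$ with $A\cdot f=1$. For large $m$ the class $A+mf$ is effective by Theorem \ref{taubes}, and one of its components is a section. Any section $S$ is embedded, since a singular point would contribute at least $2$ to $S\cdot f$. It is the union of a copy of $\Sigma^\circ$ and $\ell$ points, so it is a sphere. Finally, $S$ and the components of fibres generate a copy of the unimodular lattice of a blown-up Hirzebruch surface. It has full rank, so it equals $\Lambda$.
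\end{proof}

\begin{lemma}\label{RH}
Let $R$ be an embedded curve of genus $g$ with $R\cdot f=2$. The number $\kappa$ of fibres in which $R$ meets a component of multiplicity $2$ is at most $2g+2$.
\end{lemma}

\begin{proof}
Let $R^\circ$ be the part of $R$ over $\Sigma^\circ$. The map $R^\circ\to\Sigma^\circ$ is proper and at most two-to-one. It is open by positivity of intersections. By Sto\"\i low's theorem it is a branched covering, and its degree is $2$. So $\chi(R^\circ)\le4-2\ell$. The curve $R$ meets each of the $\kappa$ fibres in a single point, so $\chi(R^\circ)\ge2-2g-(2\ell-\kappa)$. The bound follows.
\end{proof}

\subsection{Algebraic realisation}

\begin{proposition}\label{realise}
There is a smooth projective rational surface with lattice $\Lambda$ and canonical class $K$, ruled with fibre class $f$, on which the classes of the components of $B$ are represented by a simple normal crossing divisor.
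\end{proposition}

\begin{proof}
Choose a section $S$, taking it in $B$ if possible. Let $R$ be the union of the horizontal components of $B$ other than $S$. By Theorem \ref{ruling}, $R\cdot f\le2$. From here on we use only intersection numbers and Lemma \ref{RH}.

{\it Step 1: reduction to $S\cdot R=0$.} Suppose that $S\cdot R_i>0$ for a component $R_i$ of $R$. Add an exceptional class $E$ to the lattice. Replace $S$, $R_i$, $K$ by $S-E$, $R_i-E$, $K+E$, and add $E+(f-E)$ to the list of reducible fibres. This does not change $\kappa$. Given a realisation of the new data, blowing down $E$ gives a realisation of the old data. So we may assume that $S\cdot R=0$. Put $n=-S^2$.

{\it Step 2: local models.} For the $j$-th reducible fibre, take an iterated blow-up of $\{|x|<1\}\times\PP^1$ whose central fibre has the same weighted dual graph. For $S$ and for each component of $R$, choose pairwise disjoint holomorphic discs transverse to this fibre at smooth points of its support, with the prescribed number on each component.

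The component meeting $S$ has multiplicity one, so we can blow down all the others. After shrinking the base and changing the fibre coordinate $y$, the disc for $S$ becomes $\{y=\infty\}$. The discs for $R$ remain disjoint from it. We may assume that they become $\{y=0\}$ if $R\cdot f=1$, and $\{y^2=x^{k_j}\}$ with $k_j\ge0$ if $R\cdot f=2$. In the latter case, $k_j$ is odd exactly when $R$ meets a component of multiplicity $2$.

{\it Step 3: global equations.} Compactify the total space of $\cO_{\PP^1}(n)$ by a section at infinity. This section has square $-n$, and will be $S$. Choose distinct points $x_j\in\PP^1$, one for each reducible fibre. If $R\cdot f=1$, take the zero section for $R$.

Suppose that $R\cdot f=2$. The projection of $R$ to the span of $S$ and $f$ is $2(S+nf)$, which has arithmetic genus $n-1$. The blow-ups of Step 2 resolve the germ $y^2=x^{k_j}$, and so lower the arithmetic genus by $\lfloor k_j/2\rfloor$. Thus $p_a(R)=n-1-\sum\lfloor k_j/2\rfloor$, that is,
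$$2n-\sum k_j=2p_a(R)+2-\kappa .$$
If $R$ is irreducible, this number is non-negative by Lemma \ref{RH}. Choose a section $p$ of $\cO(2n)$ vanishing to order exactly $k_j$ at $x_j$, with all other zeros simple. It has $2p_a(R)+2>0$ zeros of odd order, so $\{y^2=p\}$ is irreducible. If $R=R_1+R_2$, all $k_j$ are even and the number is $2R_1\cdot R_2\ge0$. Choose $p$ in the same way but with all other zeros double. Then $\{y^2=p\}$ is a union of two sections, which meet transversally away from the fibres over the $x_j$.

{\it Step 4: the blow-ups.} Near the fibre over $x_j$, the surface and its curves are isomorphic to the blown-down local model. When $R$ is reducible, we use $y\mapsto-y$ to match the labels of its branches. Perform the blow-ups of Step 2. The result is a projective surface whose lattice is identified with $\Lambda$ by Lemma \ref{fibres}. The generators are rational curves, so the canonical class is $K$.

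The strict transforms of the curves from Step 3 are smooth. They have the required classes, because they have the required intersections with the generators. The vertical components of $B$ are components of reducible fibres or whole irreducible fibres; for the latter we take general fibres. All crossings are simple and normal by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{projmodel}]
Take the surface from Proposition \ref{realise}. The identification of lattices preserves the positive cone, since $f$ lies in its closure on both sides. We have $-K=\Delta+\omega_0$. By Lemma \ref{generic}, the pair has a small deformation $(W,B)$ on which every negative curve not in $B$ is a $(-1)$-curve. The ruling persists under small deformations, so $f$ is nef on $W$.

Let $C\not\subset B$ be a curve on $W$. If $C^2\ge0$, then $\omega_0\cdot C>0$. Otherwise $C^2=K\cdot C=-1$ and $(K-C)\cdot f<0$. By Theorem \ref{taubes}, the class $C$ is effective on $(Y,J)$. So $\omega_0\cdot C\ge0$ by Lemma \ref{sympmodel}. Equality would make the class $C$ a sum of components of $B$. These meet $C$ non-negatively on $W$, which contradicts $C^2<0$.
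\end{proof}

\section{The Fano $3$-fold}\label{secfano}

Let $W$ be a projective model. Choose a rational $2$-form $\eta$ on $W$, and let $K$ now denote its divisor.

\subsection{The construction}

By Lemma \ref{jump}, there is a $\Q$-divisor $\be_{0+}$ of class $e_{0+}$ with $\be_{0+}\equiv\rho_{0+}$. Define $\be_t$ for the other non-integer levels by $\be_{c+}-\be_{c-}=\xi_c$. Then $\be_t$ has class $e_t$, so it is pulled back from $W_t$, and $\be_t\equiv\rho_t$ by (\ref{global}). Set
$$\cD(t)=-(K+\tD_t)-t\,\be_t .$$
By (\ref{global}), this extends to a continuous, concave, piecewise affine family of divisors on $[-u,v]$. The class of $\cD(t)$ is $\omega_t$. It is nef by Proposition \ref{propagate}, and big for $-u<t<v$.

The pair $(W,\Delta)$ is klt, and $-(K+\Delta)$ is nef and big. By the basepoint-free theorem \cite[Theorem 3.3]{KM}, $\cD(t)$ is semiample for rational $t$. Let $q_t:W\to Z_t$ be the associated contraction. For $-u<t<v$ it factors through $W_t$, where it contracts exactly those components of $B_t$ that are contracted in $M_t$. The space $Z_{-u}$ is a point, $\PP^1$ or $W_{t_0}$, according as $M_{\min}$ has dimension $0$, $2$ or $4$. The same holds for $Z_v$.

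For a concave, rational, piecewise affine family of semiample divisors which are big in the interior, \cite[Theorem 3.1]{AH} states that
$$\mathcal R=\bigoplus_{m\ge0}\ \bigoplus_{-um\le k\le vm}H^0\big(W,\lfloor m\cD(k/m)\rfloor\big)\chi^k$$
is a finitely generated normal domain. Here the part with $m=0$ is $\C$. We define $Z={\rm Proj}\,\mathcal R$, using the grading by $m$. The grading by $k$ gives a $\C^*$-action on $Z$. When the base is a curve, such families are the divisorial polytopes of \cite{IS}.

We need the following charts. Put $\cD_t^j=-j\be_{t+}$ for $j\ge0$ and $\cD_t^j=-j\be_{t-}$ for $j\le0$, where $t\pm=t$ if $t\notin\Z$. At $t=-u$ we allow only $j\ge0$, and at $t=v$ only $j\le0$. For large $m$ we have $m\cD(t+j/m)=m\cD(t)+\cD_t^j$. Let $g\in H^0(W,m\cD(t))$, with $m$ sufficiently divisible. It follows that the affine chart of $Z$ defined by $g\chi^{mt}$ has coordinate ring
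$$\bigoplus_jH^0\big(\{g\ne0\},\lfloor\cD_t^j\rfloor\big)\chi^j,$$
where $\{g\ne0\}\subset W$ is the non-vanishing locus of the section $g$. So $Z$ is covered by the open sets
$$U_t={\rm Spec}_{Z_t}\bigoplus_jq_{t*}\cO_W\big(\lfloor\cD_t^j\rfloor\big)\chi^j,\qquad t\in[-u,v]\cap\Q .$$
The set $U_t$ is the semistable locus at level $t$, and $Z_t$ is its quotient.

\subsection{Smoothness and the anticanonical class}

\begin{proposition}\label{smooth}
Locally analytically over $Z_t$, the variety $U_t$ is equivariantly isomorphic to the corresponding linear model of $M$. In particular, $Z$ is a smooth $3$-fold.
\end{proposition}

\begin{proof}
First consider the linear model itself, with $\be_\pm=\sum r_\pm(n)D_n$. Let $z^\lambda$ be a Laurent monomial of weight $j\ge0$. It defines a section of $-j\be_+$ if and only if $\langle\lambda,n^+\rangle\ge0$ for all rays $n$. This gives $\lambda_i\ge0$ for all $i$, except when $w_i$ is the only positive weight. For that index, $\lambda_i\geq 0$ follows from $j\ge0$. The case $j\le0$ is symmetric. So the formula defining $U_t$ returns $\C^3$ at the critical level, and the semistable locus in $\C^3$ at a regular level.

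It therefore suffices to identify the surface and the divisors $\be_{t\pm}$ with their toric counterparts over a neighbourhood of each point of $Z_t$, up to adding one principal divisor to both $\be_{t\pm}$.

Let $-u<t<v$. A non-trivial fibre of $W_t\to Z_t$ is a chain of rational curves, with the same self-intersections as the corresponding fibre of $Y_t\to M_t$. The other components of $B_t$ meet it transversally, at most once at each end. Add a transverse disc at any end where there is none. Contracting the chain gives a log canonical surface germ with two reduced boundary branches. Such a germ is toric \cite[Section 3.3]{Ko}. Hence the neighbourhood of the chain is toric, with the same fan as in $Y_t$. Where the fibre is a point, it lies on at most one component of $B_t$, and the identification is immediate.

At $t=-u$ we work on $W_{t_0}$. If $M_{\min}$ is a point, the identification is Lemma \ref{toricend}. If it is a sphere, $W_{t_0}\to Z_{-u}$ is a $\PP^1$-bundle and $B_{t_0}$ consists of at most two disjoint sections. This is toric locally over the base. If $\dim M_{\min}=4$, then $W_{t_0}=Z_{-u}$ and $B_{t_0}$ is empty. The level $v$ is treated in the same way.

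In each case $\be_{t\pm}$ has the same fractional part as the toric divisor, and the same degree on every curve in the fibre. The difference is thus an integral divisor of degree zero on these curves. At an interior integer level it is the same for both signs, because $\be_{c+}-\be_{c-}=\xi_c$. The first higher direct image of the structure sheaf under a proper toric morphism vanishes. So this difference is principal over a small Stein neighbourhood of the point.
\end{proof}

\begin{proposition}\label{fano}
For sufficiently divisible $m$ we have $\cO_Z(-mK_Z)\cong\cO_Z(m)$. In particular, $Z$ is Fano.
\end{proposition}

\begin{proof}
Consider the invariant rational $3$-form $\Omega=\eta\wedge d\chi/\chi$ on $Z$. Let $g\chi^k$, with $k=mt$, define a chart as above, and regard $g$ as a rational function on $W$. We claim that the rational section $g\chi^k\Omega^{-m}$ of $-mK_Z$ has no zeros or poles on this chart. Finitely many charts of one degree $m$ cover $Z$, so the claim shows that the two line bundles have the same transition functions.

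The divisor of the section is invariant. By the linear model, an invariant prime divisor $D$ in the chart is either fixed pointwise or lies over a prime divisor $P$ of $Z_{t-}$ or $Z_{t+}$.

In the second case, let $r$ be the coefficient of $P$ in the corresponding $\be_{t\pm}$, and let $\mu$ be its denominator. Then $P$ has coefficient $1-1/\mu$ in $\tD_{t\pm}$, and
$${\rm ord}_D(g\chi^k)=\mu({\rm ord}_Pg-kr),\qquad {\rm ord}_D\Omega=\mu\,{\rm ord}_P\eta+\mu-1 .$$
The order of our section along $D$ is therefore $\mu$ times the coefficient of $P$ in ${\rm div}(g)+m\cD(t)$. This is zero, because $P$ meets $\{g\ne0\}$.

If $D$ is fixed, say at the minimum, then $t=-u=-1$ and $k=-m$. The chart is the total space of a line bundle, and $D$ is its zero section. Both $\chi$ and $\Omega^{-1}$ vanish to first order along $D$, so the order is $k+m=0$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{secfinal}

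Give $Z$ an $S^1$-invariant K\"ahler form in the class $c_1(Z)$. Its reduced spaces are the quotients $Z_t$, polarised by $\cD(t)$ \cite{Ki}. By Proposition \ref{smooth}, the construction of Section \ref{secres} applied to $Z$ produces the pairs $(W_t,B_t)$. Thus $M$ and $Z$ have the same \emph{reduction data}. By this we mean the lattices $\Lambda_t\subset\Lambda$, the classes $K_t$, $e_t$, $\omega_t$, $\xi_F$, the classes of the components of $B_t$ with their behaviour under blow-down, and the linear models attached to them.

In particular, the fixed components of $M$ and $Z$ correspond bijectively and have the same weights. Corresponding surfaces have the same genus by adjunction. Corresponding $4$-dimensional components are rational surfaces with the same intersection form, so they are diffeomorphic. This proves the second statement of Theorem \ref{main}. For the first, we show that the reduction data determine the invariants in Theorem \ref{jupp}.

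\subsection{The second cohomology}

Note that $H^2(M_t,\Q)$ is the subspace of $\Lambda_t\otimes\Q$ orthogonal to the contracted components of $B_t$. The pull-back of $H^2(M_{\min},\Q)$ is $0$, $\Q\omega_{-u}$ or $\Lambda_{t_0}\otimes\Q$, according to the dimension of $M_{\min}$.

Let $V$ be the vector space of collections consisting of a class $\alpha_t\in H^2(M_t,\Q)$ for each interval between consecutive integers, and a number $\alpha(F)\in\Q$ for each fixed component. We require (\ref{jumpeq}) and
$$\alpha_{t_0}-\alpha(M_{\min})e_{t_0}\in H^2(M_{\min},\Q),\qquad \alpha_{t_1}-\alpha(M_{\max})e_{t_1}\in H^2(M_{\max},\Q).$$
The space $V$ depends only on the reduction data.

\begin{lemma}\label{H2}
The natural map $H^2_{S^1}(M,\Q)\to V$ is an isomorphism. The restrictions of a class to the fixed components, and the integral lattice in $V$, are determined by the reduction data.
\end{lemma}

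\begin{proof}
Near a fixed component $F$, the class $\alpha-\alpha(F)x$ is pulled back from $H^2(F,\Q)$. This gives the two conditions at the extrema. It also shows that $\alpha|_F$ can be read from $\alpha(F)$ and $\alpha_t-\alpha(F)e_t$, for $t$ close to $H(F)$. Restriction to the fixed set is injective \cite{Ki}, so the map to $V$ is injective.

An element of $V$ is determined by $\alpha(M_{\min})$, its class in $H^2(M_{\min},\Q)$, and the numbers $\alpha(F)$ for the components $F$ of index $2$. To see this, go up through the levels using (\ref{jumpeq}). If $F$ is a non-extremal point of index $4$ at level $c$, then $\xi_F$ is contracted in $M_{c+}$. So $\alpha_{c+}\cdot\xi_F=0$ and $\xi_F^2<0$, which determines $\alpha(F)$. If $M_{\max}$ has index greater than $2$, then $e_{t_1}\notin H^2(M_{\max},\Q)$, which determines $\alpha(M_{\max})$. Since $H$ is a perfect Morse--Bott function, we get $\dim V\le1+b_2(M)$. Hence the map is an isomorphism.

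We claim that $\alpha$ is integral if and only if $\alpha|_{M_{\min}}$ is integral and, for every $w\geq 1$,
$$\alpha(F)-\alpha(F')\in w\Z\quad\text{whenever $F$ and $F'$ lie in one component of }M^{\Z_w}.$$
The condition is necessary, because the character of $\Z_w$ on the fibres of an equivariant line bundle is locally constant on $M^{\Z_w}$. For sufficiency, Morse theory shows that $H_2(M,\Z)$ is generated by $H_2(M_{\min},\Z)$ and gradient spheres going down from the components of index $2$. On a gradient sphere with stabiliser $\Z_w$ joining $F$ to $F'$, the class $\alpha$ takes the value $\pm(\alpha(F)-\alpha(F'))/w$. This proves the claim.

Finally, for $w\ge2$ the trace of $M^{\Z_w}$ in $M_t$ is the image of a union of components of $B_t$, specified by the linear models. These models and the blow-downs also specify how the traces at neighbouring levels are attached to each other and to the fixed components. So the reduction data determine which fixed components lie in one component of $M^{\Z_w}$.
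\end{proof}

\subsection{The diffeomorphism}

\begin{proof}[Proof of Theorem \ref{main}]
Both $M$ and $Z$ are simply connected. Their fixed components have torsion-free homology, and the Hamiltonians are perfect over $\Q$. The Morse--Bott inequalities over each finite field then show that $M$ and $Z$ have torsion-free homology. For each of them, $b_3$ is twice the sum of the genera of the fixed surfaces. So $b_3(M)=b_3(Z)$.

Lemma \ref{H2} gives an isomorphism $H^2_{S^1}(Z,\Z)\cong H^2_{S^1}(M,\Z)$, compatible with restriction to the fixed components. It preserves $x$, which corresponds to the collection $\alpha_t=e_t$, $\alpha(F)=1$. It preserves $c_1^{S^1}$, which corresponds to $\alpha_t=\omega_t+te_t$, $\alpha(F)=H(F)$. Dividing by $x$, we obtain an isomorphism $H^2(Z,\Z)\cong H^2(M,\Z)$ that preserves $c_1$, and hence $w_2$.

Next we compare the equivariant Chern classes of the normal bundles of the fixed components. At a point they are given by the weights. At a $4$-dimensional component the normal bundle has class $\pm e_t$, and $p_1$ of the component is three times its signature. At a surface $F$, split the normal bundle into line bundles with weights $w_1,w_2$ and degrees $n_1,n_2$. If $F$ lies at an interior level $c$, the numbers $n_i/w_i$ are determined by $e_{c\pm}\cdot F$. If $F$ is extremal, then $n_1+n_2=c_1(M)\cdot F-2$. In that case the equivariant Euler class of the normal bundle vanishes on a nearby level. This gives
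$$w_1w_2\,e_t^2=\pm(w_1n_2+w_2n_1)\,e_t\cdot f_F,$$
where $f_F$ is the fibre of $M_t\to F$, the sign is universal, and $e_t\cdot f_F\neq0$. So $w_1n_2+w_2n_1$ is determined as well. In all cases the equivariant Chern classes agree for $M$ and $Z$.

The Atiyah--Bott--Berline--Vergne formula now gives the same values of $\int\alpha\beta\gamma$ and $\int\alpha\,p_1$ on $M$ and $Z$, for all degree two classes $\alpha,\beta,\gamma$. Theorem \ref{jupp} provides the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Dividing by the kernel, we may assume that the action is effective. Smooth Fano $3$-folds form $105$ deformation families. They satisfy $c_1^3\le64$ and $b_2\le10$, and those with $b_2\ge6$ are products of $\PP^1$ with a del Pezzo surface (see \cite{IP,MM}). The corollary follows from Theorem \ref{main}. The two bounds are attained by $\PP^3$ and by the product of $\PP^1$ with a del Pezzo surface of degree $1$.
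\end{proof}

\appendix

\section{Appendix. Negative curves on a general deformation}

The vanishing of obstructions below is familiar for log del Pezzo surfaces; compare \cite{HP}. We need a variant that also removes unwanted curves. The tool is the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV}: on a smooth projective surface with a simple normal crossing divisor $D$, a big line bundle has no non-zero map to $\Omega^1(\log D)$.

\begin{lemma}\label{generic}
Let $W$ be a smooth projective rational surface and $B$ a simple normal crossing divisor on it. Suppose that $-K_W$ is the sum of an effective $\Q$-divisor supported on $B$ and a class in the positive cone. Then $(W,B)$ has arbitrarily small deformations on which every curve $C\not\subset B$ with $C^2<0$ is a $(-1)$-curve.
\end{lemma}

\begin{proof}
Small deformations of $W$ are projective and rational. The hypothesis persists under small deformations of the pair, and it implies that $-K_W$ is big. Put $\mathcal T=T_W(-\log B)$. Then $H^2(\mathcal T)$ is dual to $H^0(\Omega^1(\log B)\otimes K_W)$, which is zero. So the pair has a Kuranishi family over a ball \cite{Ka}. Since $H^2$ vanishes, $H^1(\mathcal T)$ commutes with base change. Hence the Kodaira--Spencer map is surjective at all points near the centre.

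All line bundles extend over the family. Outside a countable union of proper analytic subsets of the base, $h^0$ of every line bundle is locally constant. Replace $(W,B)$ by such a fibre. By Grauert's theorem, every curve $C\subset W$ extends to the nearby fibres. Therefore the natural map $\phi:\mathcal T\to\cO_C(C)$ induces zero on $H^1$.

Let $C\not\subset B$, and suppose that $H^1(\cO_C(C))\ne0$. By duality on $C$ there is a non-zero map $s:\cO_C(C)\to\omega_C$. Consider the sequence
$$0\to K_W\to K_W(C)\to\omega_C\to0 .$$
The obstruction to lifting $s\phi$ to $K_W(C)$ lies in ${\rm Ext}^1(\mathcal T,K_W)=H^1(\mathcal T)^*$. It is the composition $H^1(\mathcal T)\to H^1(\omega_C)\to H^2(K_W)$, so it vanishes. We obtain a lift $\sigma:\mathcal T\to K_W(C)$. It is non-zero, since $\phi$ is surjective at the generic point of $C$.

Let $h$ be a local equation of $C$. As $\phi$ is contraction with $dh/h$, locally
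$$\sigma=\tilde s\otimes\frac{dh}{h}+\sigma',$$
where $\tilde s$ is a section of $K_W$ and $\sigma'$ is a section of $K_W\otimes\Omega^1(\log B)$. Let $\pi$ be a log resolution of $B+C$. Both terms pull back to forms with logarithmic poles along $\pi^{-1}(B+C)$. So $\sigma$ gives a non-zero map from the big line bundle $\pi^*K_W^{-1}$ to the sheaf of logarithmic $1$-forms. This is a contradiction.

Hence $C^2+1-p_a(C)=\chi(\cO_C(C))\ge0$. If $C^2<0$, it follows that $C^2=-1$ and $p_a(C)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} K. Altmann, J. Hausen. Polyhedral divisors and algebraic torus actions. Math. Ann. 334 (2006).

\bibitem{BMSZ} M. Brown, J. McKernan, R. Svaldi, H. Zong. A geometric characterization of toric varieties. Duke Math. J. 167 (2018).

\bibitem{CK} I. Charton, L. Kessler. Monotone symplectic six-manifolds that admit a Hamiltonian GKM action are diffeomorphic to smooth Fano threefolds. arXiv:2308.10541.

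\bibitem{CSS} I. Charton, S. Sabatini, D. Sepe. Compact monotone tall complexity one $T$-spaces. arXiv:2307.04198.

\bibitem{Chen} W. Chen. Resolving symplectic orbifolds with applications to finite group actions. arXiv:1708.09428.

\bibitem{Cho} Y. Cho. Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions. arXiv:1912.13172.

\bibitem{EV} H. Esnault, E. Viehweg. Lectures on vanishing theorems. Birkh\"auser, 1992.

\bibitem{FP1} J. Fine, D. Panov. Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle. Geom. Topol. 14 (2010).

\bibitem{FP2} J. Fine, D. Panov. Circle-invariant fat bundles and symplectic Fano $6$-manifolds. J. London Math. Soc. 91 (2015).

\bibitem{Fu} A. Futaki. The Ricci curvature of symplectic quotients of Fano manifolds. Tohoku Math. J. 39 (1987).

\bibitem{Go} L. Godinho. Blowing up symplectic orbifolds. Ann. Global Anal. Geom. 20 (2001).

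\bibitem{GS} V. Guillemin, S. Sternberg. Birational equivalence in the symplectic category. Invent. Math. 97 (1989).

\bibitem{HP} P. Hacking, Yu. Prokhorov. Smoothable del Pezzo surfaces with quotient singularities. Compos. Math. 146 (2010).

\bibitem{Ha} B. Harbourne. Anticanonical rational surfaces. Trans. Amer. Math. Soc. 349 (1997).

\bibitem{HLS} H. Hofer, V. Lizan, J.-C. Sikorav. On genericity for holomorphic curves in four-dimensional almost-complex manifolds. J. Geom. Anal. 7 (1997).

\bibitem{IS} N. Ilten, H. S\"u\ss. Polarized complexity-1 $T$-varieties. Michigan Math. J. 60 (2011).

\bibitem{IP} V. Iskovskikh, Yu. Prokhorov. Fano varieties. Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem{Ju} P. Jupp. Classification of certain $6$-manifolds. Proc. Cambridge Philos. Soc. 73 (1973).

\bibitem{Ka} Y. Kawamata. On deformations of compactifiable complex manifolds. Math. Ann. 235 (1978).

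\bibitem{KW} L. Kessler, N. Wardenski. On isomorphisms of semi-free Hamiltonian $S^1$-manifolds and fixed point data. arXiv:2505.14000.

\bibitem{Ki} F. Kirwan. Cohomology of quotients in symplectic and algebraic geometry. Princeton University Press, 1984.

\bibitem{Ko} J. Koll\'ar. Singularities of the minimal model program. Cambridge University Press, 2013.

\bibitem{KM} J. Koll\'ar, S. Mori. Birational geometry of algebraic varieties. Cambridge University Press, 1998.

\bibitem{KSZ} P. Konstantis, S. Sabatini, L. Zoller. Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces. arXiv:2606.28768.

\bibitem{Li} H. Li. $\pi_1$ of Hamiltonian $S^1$ manifolds. Proc. Amer. Math. Soc. 131 (2003).

\bibitem{LL} T.-J. Li, A. Liu. General wall crossing formula. Math. Res. Lett. 2 (1995).

\bibitem{LN} T.-J. Li, S. Ning. Symplectic log Kodaira dimension $-\infty$, affine-ruledness and unicuspidal rational curves. arXiv:2501.14668.

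\bibitem{Lin} Y. Lin. The log-concavity conjecture for the Duistermaat--Heckman measure revisited. Int. Math. Res. Not. (2008).

\bibitem{LP} N. Lindsay, D. Panov. $S^1$-invariant symplectic hypersurfaces in dimension $6$ and the Fano condition. J. Topol. 12 (2019); arXiv:1711.03126.

\bibitem{Mc} D. McDuff. Some $6$-dimensional Hamiltonian $S^1$-manifolds. J. Topol. 2 (2009).

\bibitem{MM} S. Mori, S. Mukai. Classification of Fano $3$-folds with $B_2\ge2$. Manuscripta Math. 36 (1981); erratum, 110 (2003).

\bibitem{Re} A. Reznikov. Symplectic twistor spaces. Ann. Global Anal. Geom. 11 (1993).

\bibitem{Sa} D. Salamon. Uniqueness of symplectic structures. Acta Math. Vietnam. 38 (2013).

\bibitem{Ta} C. Taubes. SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves. J. Amer. Math. Soc. 9 (1996).

\bibitem{To} S. Tolman. On a symplectic generalization of Petrie's conjecture. Trans. Amer. Math. Soc. 362 (2010).

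\bibitem{Zh} A. Zhubr. Closed simply connected six-dimensional manifolds: proofs of classification theorems. Algebra i Analiz 12 (2000).

\end{thebibliography}

\end{document}
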